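\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\local}{$\mathsf{LOCAL}$}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Deterministic Distributed Edge-Coloring\\ in Sublogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every $n$-node graph of maximum degree $\Delta$ can be $(2\Delta-1)$-edge-colored by a deterministic distributed algorithm in $O(\sqrt{\log n\cdot\log^* n})$ rounds. The best published bounds were $\tilde O(\log^{5/3}n)$, by Ghaffari and Grunau [FOCS'24], and $O(\log^{12}\Delta+\log^*n)$, by Balliu, Brandt, Kuhn, and Olivetti [PODC'22]. Edge-coloring is thus the first of the four classic symmetry breaking problems to have a sublogarithmic deterministic algorithm on general graphs. It is also polynomially easier than maximal matching and maximal independent set, which need $\Omega(\log n/\log\log n)$ rounds deterministically.

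\medskip
The main new tool is \emph{deterministic slack generation}. We compute a partial coloring in which any two adjacent nodes of high degree have $\eps\Delta$ colors in common, in $O(\log_{1/\eps}n+\log(1/\eps)\cdot\log^*n)$ rounds. A list-coloring procedure based on two-party random selection then completes the coloring in $O(\log(1/\eps)\cdot\log^*n)$ rounds.

\medskip
The same method gives a randomized $(2\Delta-1)$-edge-coloring algorithm with round complexity $O(\sqrt{\log\log n\cdot\log^*n})$. For $\Delta$ above an absolute constant, it also gives a deterministic $(2\Delta-2)$-edge-coloring algorithm with round complexity $O(\log_\Delta n+\sqrt{\log n\cdot\log^*n})$, in which the first term is known to be necessary.
\end{abstract}

\section{Introduction and Related Work}

We work in the \local\ model of Linial~\cite{Lin92}. The network is a simple graph $G=(V,E)$ with $n$ nodes and maximum degree $\Delta$. The nodes know $n$ and $\Delta$ and have distinct identifiers of $O(\log n)$ bits. In each synchronous round, a node may do any computation and send a message of any size to each neighbor. The cost of an algorithm is its number of rounds.

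Four problems have served as the benchmarks of this model: maximal independent set (MIS), maximal matching, $(\Delta+1)$-vertex-coloring, and $(2\Delta-1)$-edge-coloring~\cite{PR01,BE13}. For three decades, the main question was whether they all have deterministic algorithms with $\poly\log n$ rounds. Fischer, Ghaffari, and Kuhn~\cite{FGK17} answered it for edge-coloring, with a bound of $O(\log^7\Delta\cdot\log n)$. Rozho\v{n} and Ghaffari~\cite{RG20} later answered it for all four problems. Further work~\cite{GHK18,Har19,GK21} lowered the exponents, and the best published bound in terms of $n$, for each of the four, is the $\tilde O(\log^{5/3}n)$ of Ghaffari and Grunau~\cite{GG24}. See \cite{BMV26,MNS26,FK26} for recent work on related coloring problems.

The question now is what the true complexities are. Maximal matching and MIS need $\Omega(\log n/\log\log n)$ rounds deterministically~\cite{BBHORS21}, and for MIS this holds even with randomization~\cite{KS26}. These lower bounds also limit the usual approach to edge-coloring, since \cite{FGK17} reduces it to hypergraph maximal matching and \cite{GG24} solves it through MIS. For edge-coloring itself, however, the only known lower bound is $\Omega(\log^*n)$~\cite{Lin92}.

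There are signs that edge-coloring is easier than matching. Elkin, Pettie, and Su~\cite{EPS15} proved this for randomized algorithms. Balliu, Brandt, Kuhn, and Olivetti~\cite{BBKO22} gave a deterministic algorithm with $O(\log^{12}\Delta+\log^*n)$ rounds, which is sublogarithmic for $\Delta\le 2^{o(\log^{1/12}n)}$. This leaves the following question.

\begin{quote}
\emph{Can $(2\Delta-1)$-edge-coloring be solved deterministically in sublogarithmic time on all graphs?}
\end{quote}

\subsection{Our Contributions}

\paragraph{Sublogarithmic Deterministic Edge-Coloring} We show that it can, by a polynomial margin.

\begin{theorem}\label{thm:main}
Every $n$-node graph of maximum degree $\Delta$ can be $(2\Delta-1)$-edge-colored deterministically in $O(\sqrt{\log n\cdot\log^*n})$ rounds of the \local\ model.
\end{theorem}

Together with \cite{BBHORS21}, this separates the deterministic complexity of edge-coloring, as a function of $n$, from those of maximal matching and MIS.

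\paragraph{Faster Randomized Edge-Coloring} The best published randomized bound is $\tilde O(\log^{5/3}\log n)$ rounds~\cite{CLP20,GG24}. We obtain the corresponding improvement.

\begin{theorem}\label{thm:rand}
Every $n$-node graph of maximum degree $\Delta$ can be $(2\Delta-1)$-edge-colored, with high probability, by a randomized algorithm in $O(\sqrt{\log\log n\cdot\log^*n})$ rounds.
\end{theorem}

\paragraph{A Trade-off Below the Greedy Threshold} For large $\Delta$, we prove both theorems by solving a harder problem, in which fewer than $2\Delta-1$ colors are allowed.

\begin{theorem}\label{thm:tradeoff}
There is a constant $\eps_0>0$ such that, whenever $1/\Delta\le\eps\le\eps_0$, an edge-coloring with at most $(2-\eps)\Delta-1$ colors can be computed deterministically in
\[
O\left(\frac{\log n}{\log(1/\eps)}+\log(1/\eps)\cdot\log^*n\right)
\]
rounds. A randomized algorithm achieves, with high probability, the same bound with $\log\log n$ in place of $\log n$.
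\end{theorem}

\subsection{Other Implications}

\paragraph{Coloring with $2\Delta-2$ Colors} Chang, He, Li, Pettie, and Uitto~\cite{CHLPU20} proved that deterministic $(2\Delta-2)$-edge-coloring needs $\Omega(\log_\Delta n)$ rounds. Jakob, Maus, and Schager~\cite{JMS25} reduced this problem to $(2\Delta-1)$-edge-coloring in $O(\log n)$ rounds. We match the lower bound for all degrees from a large constant up to $2^{\sqrt{\log n/\log^*n}}$.

\begin{corollary}\label{cor:fewer}
For $\Delta\ge1/\eps_0$, a $(2\Delta-2)$-edge-coloring can be computed deterministically in $O(\log_\Delta n+\sqrt{\log n\cdot\log^*n})$ rounds.
\end{corollary}

\subsection{Our Method, in a Nutshell}

The algorithm has two components. One halves the degree of the uncolored graph in $O(\log^*n)$ rounds. Used alone, it would have to be repeated $\log\Delta$ times. The other saves $\eps\Delta$ colors, so that we can stop after $O(\log(1/\eps))$ halvings and finish with the saved colors.

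\paragraph{Slack, and Why It Is Hard to Generate} If the same color appears at both ends of an uncolored edge, then this edge has lost two competitors but only one color. Randomized algorithms get many such coincidences by trying random colors~\cite{EPS15}. A deterministic algorithm cannot guarantee them by looking only at a small neighborhood, as it would then beat the lower bound of \cite{CHLPU20}. But that lower bound is $\Omega(\log_\Delta n)$, so it is weak exactly when $\log\Delta$ halvings are too many.

\paragraph{Planning the Coincidences} We divide the nodes into classes and set aside a block of colors for each \emph{pair} of classes. Each node tries to collect all colors of all blocks that involve its class. If every node nearly succeeds, then any two nodes share most of a block.

Each color is wanted by only two classes, and we choose the classes to be sparse at distance two. Hence the nodes that want a given color have many more possible partners than competitors. After some preparation, assigning partners becomes a bipartite matching problem in which Hall's condition holds with a factor $p=\eps^{-\Omega(1)}$ to spare. The local version of Hall's theorem, due to Brandt, Maus, Narayanan, Schager, and Uitto~\cite{BMNSU25}, solves such a problem in $O(\log_pn)$ rounds. That theorem has been applied to edge-coloring before~\cite{BMNSU25,JMS25,MNS26}. What is new here is the reduction of slack generation to instances with large expansion.

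\paragraph{Halving the Degree} We view the two ends of an edge as two parties who must select a color from a common list without trusting each other. Each node takes part in many selections at once and wants their outcomes to be distinct. We adapt the iterated random shift protocol of Sanghvi and Vadhan~\cite{SV08}, which repeatedly shrinks the set of candidates to polylogarithmic size. We show that a node can replace its random choices by fixed ones that work against all replies of its neighbors. The step from coloring with long lists to degree halving is standard; see, e.g., \cite{FHK16}.

\paragraph{Known Tools} We use the following two results as black boxes.

\begin{lemma}[Linial~\cite{Lin92}]\label{lem:linial}
A graph of maximum degree $d\ge1$ can be properly vertex-colored with $O(d^2)$ colors deterministically in $O(\log^*n)$ rounds.
\end{lemma}

\begin{lemma}[Kuhn~\cite{Kuh09}; weighted form by Kawarabayashi and Schwartzman~\cite{KS18}]\label{lem:defective}
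Given a graph with nonnegative edge weights and a number $t\ge1$, one can partition the nodes deterministically in $O(\log^*n)$ rounds into $O(t^2)$ classes such that, at every node, the edges to its own class carry at most a $1/t$ fraction of its total edge weight.
\end{lemma}

\section{Degree Halving via Random Selection}\label{sec:halving}

In a \emph{greedy instance}, each edge $e$ has a list $L_e$ of at least $d_e+1$ colors, where $d_e$ is the number of edges adjacent to $e$. Whenever we color an edge, we delete it and remove its color from the adjacent lists. What remains is again a greedy instance. The goal of this section is the following lemma.

\begin{lemma}[Degree Halving]\label{lem:halving}
Given a greedy instance of maximum degree at most $d$, one can deterministically color some of its edges in $O(\log^*n)$ rounds so that the remaining instance has maximum degree at most $d/2$.
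\end{lemma}

Throughout the paper, $Q$ denotes the constant $2^{15}$. We make no attempt to optimize constants.

\subsection{Shrinking the Lists}

We will shorten the lists while keeping each color rare at each node.

\begin{definition}[List System]
A \emph{$(K,\lambda)$-system} assigns to every edge $e$ a sequence $S_e\colon\Z_K\to L_e$, possibly with repetitions, such that at every node each color occurs at most $\lambda K$ times in total in the sequences of the incident edges.
\end{definition}

A node will pick $m$ positions in each of its sequences, and the other endpoint will shift them cyclically. The next lemma gives positions that are good for all shifts. It describes a computation inside a single node, and we prove it in Appendix~\ref{app}.

\begin{lemma}[Shift-Resistant Sampling]\label{lem:sampling}
Let $K\ge2$, $0<\lambda\le1$, and $0<\delta\le1/4$. Let $m\ge20\delta^{-2}\ln K$ be an integer such that $\delta m$ is an integer. Let $h$ be an integer such that
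\[
\text{(a)}\quad h\ge\lambda m+\frac1{2\delta},\qquad\text{or}\qquad\text{(b)}\quad h=1\text{ and }\lambda m\le\delta.
\]
Let $(S_e)_{e\in I}$ be finitely many sequences indexed by $\Z_K$, in which each color occurs at most $\lambda K$ times in total. Then there are offsets $a_{e,1},\dots,a_{e,m}\in\Z_K$, for $e\in I$, with the following property. For every choice of shifts $b_e\in\Z_K$, one can discard, for each $e$, at most $\delta m$ of the $m$ entries $S_e(a_{e,i}+b_e)$ so that each color occurs at most $h$ times among all remaining entries.
\end{lemma}

\begin{lemma}[Basic Shrinking]\label{lem:basic}
Let $K,\lambda,\delta,m,h$ be as in Lemma~\ref{lem:sampling}. In two rounds, a $(K,\lambda)$-system on a multigraph can be turned into a system with sequences of length $(1-2\delta)m^2$ in which each color occurs at most $hm$ times at each node.
\end{lemma}

\begin{proof}
Each node applies Lemma~\ref{lem:sampling} to its incident edges and sends the offsets of each edge to the other endpoint. Consider an edge $e=\{u,v\}$, with offsets $a_1,\dots,a_m$ from $u$ and $a'_1,\dots,a'_m$ from $v$. Both ends form the $m\times m$ table with entries $S_e(a_i+a'_j)$.

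For each $j\in\{1,\dots,m\}$, every node invokes the property of its offsets, taking as the shift of each incident edge the $j$-th offset received over that edge. In the table of $e$, node $u$ thereby discards at most $\delta m$ entries per column, and $v$ at most $\delta m$ entries per row. Among the entries that a node keeps, each color occurs at most $h$ times per index $j$, hence at most $hm$ times overall. In the second round, the endpoints exchange their decisions. The new sequence of $e$ consists of the first $(1-2\delta)m^2$ entries kept by both.
\end{proof}

\begin{lemma}[Iterated Shrinking]\label{lem:iterated}
Suppose that all degrees are at most $d\ge1$ and all lists have at least $Q^2d$ colors. In $O(1+\log^*d)$ rounds, one can compute a $(Q^2,1/Q)$-system. That is, every edge gets $Q^2$ entries, and each color occurs at most $Q$ times at each node.
\end{lemma}

\begin{proof}
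Taking $K=Q^2d$ distinct colors from each list gives a $(K,Q^{-2})$-system.

Given a $(K,\lambda)$-system with $\lambda\le1$ and an integer $q\ge20\ln K$, we can apply Lemma~\ref{lem:basic} with $\delta=1/q$, $m=q^3$, and $h=\lceil\lambda m+q/2\rceil\le\lambda m+q$. This gives a $(K',\lambda')$-system with
\begin{equation}\label{eq:step}
K'\le q^6\qquad\text{and}\qquad\lambda'\le\frac{\lambda+q^{-2}}{1-2/q}.
\end{equation}
Let $q_0=Q$ and $q_{i+1}=\lfloor\exp(q_i/120)\rfloor\ge2q_i$. Let $t=O(1+\log^*d)$ be the first index with $q_t\ge20\ln(Q^2d)$. We apply the above step with $q=q_t,q_{t-1},\dots,q_0$, in this order. Each step is allowed by the previous one, since $q_i\ge20\ln(q_{i+1}^6)$. Moreover, $\sum_iq_i^{-2}\le2Q^{-2}$ and $\prod_i(1-2/q_i)\ge1/2$. By \eqref{eq:step}, we have $\lambda\le6Q^{-2}$ at all times, and $K\le Q^6$ at the end.

Now replace every edge by two parallel copies with the same sequence. This gives a $(K,12Q^{-2})$-system. Apply Lemma~\ref{lem:basic} once more, with $\delta=1/4$, $m=Q$, and $h=1$. Its conditions hold because $Q\ge320\ln(Q^6)$ and $12/Q\le1/4$. Every copy gets $Q^2/2$ entries, and each color occurs at most $Q$ times at each node. Finally, concatenate the sequences of the two copies of each edge.
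\end{proof}

\subsection{Coloring with Long Lists}

\begin{lemma}\label{lem:bipartite}
Consider a bipartite graph in which every node knows its side, all degrees are at most $d\ge1$, and all lists have at least $Q^2d$ colors. Its edges can be properly colored from their lists deterministically in $O(1+\log^*d)$ rounds.
\end{lemma}

\begin{proof}
Compute the system of Lemma~\ref{lem:iterated}. Any $f$ edges at one node have $fQ^2$ entries, and so at least $fQ$ distinct colors. By Hall's theorem, each left node can select for each of its edges a set of $Q$ colors from its sequence so that these sets are pairwise disjoint. It sends them to the right nodes.

At a right node, each received set has $Q$ colors, and each color lies in at most $Q$ of the sets. By Hall's theorem again, the node can choose distinct representatives. These form a proper edge-coloring.
\end{proof}

\begin{lemma}\label{lem:linear}
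There is a constant $C$ such that any graph of maximum degree at most $d$ can be edge-colored with at most $Cd$ colors deterministically in $O(\log^*n)$ rounds.
\end{lemma}

\begin{proof}
We may assume $d\ge1$. Apply Lemma~\ref{lem:iterated} with all lists equal to $\{1,\dots,Q^2d\}$, and label each edge by the first entry of its sequence. Each edge is adjacent to fewer than $2Q$ edges with the same label. Apply Lemma~\ref{lem:linial} to the graph of these adjacencies, and color each edge by the pair of its label and the resulting color.
\end{proof}

\subsection{Wrap-up}

\begin{proof}[Proof of Lemma~\ref{lem:halving}]
By Lemma~\ref{lem:defective}, partition the nodes into $O(1)$ classes so that each node has at most $d/2$ edges to its own class. Call the edges between different classes \emph{crossing}. Let $d'=\max\{1,\lfloor d/(2Q^2)\rfloor\}$. Each node divides its edges into $O(1)$ numbered groups of size at most $d'$. We partition the crossing edges into $O(1)$ \emph{pieces} according to the class and the group number at each of their two ends. Each piece is bipartite, with known sides, and has maximum degree at most $d'$.

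We process the pieces one after another. In each, we color all edges whose current lists have more than $d/2$ colors. If $d'=1$, the piece is a matching and this is immediate. Otherwise $d/2\ge Q^2d'$, and we use Lemma~\ref{lem:bipartite}.

Suppose that some node ends with more than $d/2$ uncolored edges. One of them is crossing. Since the remaining instance is greedy, this edge still has more than $d/2$ colors. Lists only shrink, so it would have been colored with its piece, a contradiction.
\end{proof}

\section{Deterministic Slack Generation}\label{sec:slack}

For a partial edge-coloring, let $U(v)$ be the set of colors on the edges at $v$. Call a node \emph{full} if its degree is at least $\Delta/2$. This section proves our main lemma.

\begin{lemma}[Slack Generation]\label{lem:slack}
There is a constant $p_0$ such that the following holds for all integers $p\ge p_0$ and $\Delta\ge p^{18}$. Let $s=\lfloor\Delta/p^{17}\rfloor$. One can compute a proper partial edge-coloring with colors from $\{1,\dots,\Delta\}$ such that
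\[
|U(u)\cap U(v)|\ge s/2\qquad\text{for all full nodes }u,v,
\]
deterministically in $O(\log_pn+\log p\cdot\log^*n)$ rounds, or with high probability in $O(\log_p\log n+\log p\cdot\log^*n)$ rounds.
\end{lemma}

Section~\ref{sec:hall} provides the matching subroutine. Section~\ref{sec:algorithm} describes the algorithm, and Section~\ref{sec:analysis} completes its analysis.

\subsection{Matching Demands to Slots}\label{sec:hall}

An \emph{assignment instance} is a bipartite graph between \emph{demands} and \emph{slots} in which every demand has a neighbor. A \emph{solution} is a matching that covers all demands. The \emph{load} of a slot is the sum of $1/\deg(x)$ over its neighbors $x$. If all loads are at most $1/p$, then every set $X$ of demands has at least $p|X|$ neighbors, because it contributes a total load of $|X|$ to them.

The next lemma is the local Hall theorem of Brandt et al.~\cite{BMNSU25}, restated for loads in place of degree ratios. The argument is theirs. We include it because our demands have very different degrees.

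\begin{lemma}\label{lem:hall}
Let $p\ge2$. An assignment instance with loads at most $1/p$ and at most $N$ demands per connected component can be solved deterministically in $O(1+\log_pN)$ rounds.
\end{lemma}

\begin{proof}
Call a matching \emph{closed} if every neighbor of a matched slot is matched. We first show that every demand $x$ is covered by a closed matching $M_x$ that lies within distance $2\log_pN+2$ of $x$.

Start with the empty matching, and enlarge it as follows while $x$ is unmatched. Let $X_i$ be the set of unmatched demands within distance $2i$ of $x$. There is an $i\le\log_pN$ with $|X_{i+1}|\le p|X_i|$. Let $W$ be the set of neighbors of $X_i$. These slots are unmatched, as the current matching is closed. For $W'\subseteq W$, let $\Gamma(W')$ be the set of unmatched neighbors of $W'$. Then
\[
|\Gamma(W)|\le|X_{i+1}|\le p|X_i|\le|W|.
\]
Choose a minimal nonempty $W'\subseteq W$ with $|\Gamma(W')|\le|W'|$. By minimality, every nonempty proper subset $W''$ of $W'$ has $|\Gamma(W'')|>|W''|$. Also, every slot of $W$ has an unmatched neighbor. Hence $|\Gamma(W')|=|W'|$, and Hall's theorem gives a perfect matching between $W'$ and $\Gamma(W')$. Adding it keeps the matching closed and within the stated distance. The matching grows each time, so eventually it covers $x$.

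In the algorithm, each demand $x$ collects its neighborhood, computes $M_x$, and sends it to the demands that it covers. Among the matchings that cover it, each demand follows the one whose creator has the smallest identifier. Suppose that demands $y$ and $y'$ follow $M$ and $M'$ and obtain the same slot. As both matchings are closed, $M$ covers $y'$ and $M'$ covers $y$. Thus they have the same creator, so $M=M'$ and $y=y'$.
\end{proof}

The randomized version is a routine use of shattering; similar statements appear in \cite{BMNSU25,MNS26}. We use the following standard fact~\cite{BEPS16}. Let $H$ have $\poly(n)$ nodes and degrees at most $D\ge2$. Suppose that each node is marked with probability at most $D^{-c}$, for a sufficiently large constant $c$, and that nodes at pairwise distance at least $4$ are marked independently. Then, with high probability, every connected set of marked nodes has size at most $D^{O(1)}\log n$.

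\begin{lemma}\label{lem:hallrand}
Let $p$ be at least a sufficiently large constant. An assignment instance with $\poly(n)$ demands, loads at most $1/p$, and degrees at most $p^{16}$ can be solved with high probability in $O(1+\log_p\log n)$ rounds.
\end{lemma}

\begin{proof}
Each slot independently offers itself to at most one neighbor, choosing $x$ with probability $p/(2\deg(x))$. With probability at least $1/2$, it makes no offer and is \emph{free}. A demand $x$ is \emph{bad} if it gets no offer or has fewer than $\deg(x)/4$ free slots. The load bound gives $\deg(x)\ge p$. So, by a Chernoff bound, $x$ is bad with probability at most $\exp(-p/2)+\exp(-p/16)$.

All slots adjacent to a bad demand withdraw their offers and become free. Each demand that still has an offer accepts one. Every remaining demand has at least a quarter of its slots free. Thus the remaining demands and the free slots form an instance with loads at most $4/p$.

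Let $H$ be the graph that joins two demands if they share a slot. Its degrees are at most $p^{32}$. A demand remains only if it or one of its $H$-neighbors is bad. This has probability at most $4p^{32}\exp(-p/16)$, and it depends only on the slots of these demands. By the fact above, the components of the remaining instance have at most $p^{O(1)}\log n$ demands with high probability. We solve them by Lemma~\ref{lem:hall}.
\end{proof}

\subsection{The Slack Generation Algorithm}\label{sec:algorithm}

\subsubsection*{Outline}

Suppose that node $u$ wants color $c$. It needs an edge $\{u,w\}$ that is used for no other color, and it needs to be the only node that brings $c$ to $w$. These are two resources, while Lemma~\ref{lem:hall} allocates only one. We therefore deal with them in turn.

Part~I decides which node wants which colors. Part~II gives each edge at most one owner, and Part~III gives it at most one tentative color. The tentative colors are spread so that nearly every wanted color has many edges at its owner and comparatively few at the other endpoints. Part~IV then allocates the second resource. All inequalities below assume that $p_0$ is large enough.

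\subsubsection*{The Algorithm}

\paragraph{Part I, Classes and Blocks} Give each pair of distinct nodes a weight equal to their number of common neighbors, plus $\Delta$ if they are adjacent. Each node has total weight at most $2\Delta^2$. Apply Lemma~\ref{lem:defective} to $G^2$ with these weights and $t=64p^4$. We get $k=O(p^8)$ classes, where we may assume $k\ge2$, such that each node has weight at most $\Delta^2/(32p^4)$ to its own class.

A class is \emph{rare at} a node $w$ if it contains at most $\Delta/p^4$ neighbors of $w$. An edge $\{u,w\}$ is \emph{good for $u$} if $u$ and $w$ are in different classes and the class of $u$ is rare at $w$.

\begin{lemma}\label{lem:good}
Every full node has at least $\Delta/3$ good edges.
\end{lemma}

\begin{proof}
Let $u$ be a full node in class $a$. A neighbor at which $a$ is not rare has more than $\Delta/p^4-1\ge\Delta/(2p^4)$ other neighbors in class $a$, and it contributes that much to the weight between $u$ and its class. So there are at most $\Delta/16$ such neighbors. A neighbor in class $a$ contributes at least $\Delta$, so there are at most $\Delta/32$ of those. Finally, $1/2-1/16-1/32>1/3$.
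\end{proof}

For every unordered pair of distinct classes $a,b$, fix a \emph{block} $B_{ab}$ of $s$ colors, with different blocks disjoint. Since $k^2s\le\Delta$, the blocks fit into $\{1,\dots,\Delta\}$. A full node in class $a$ \emph{wants} all colors in $\bigcup_{b\ne a}B_{ab}$. Other nodes want no colors.

\paragraph{Part II, Pools and Owners} Each full node $u$ divides its good edges into two \emph{pools} of at least $\Delta/8$ edges each, such that, for every class that is rare at $u$, all good edges to that class lie in the same pool. To do so, it fills the first pool until it has at least $\Delta/8$ edges, adding at most $\Delta/p^4$ edges at a time. By Lemma~\ref{lem:good}, enough edges remain for the second pool.

Let $a$ be the class of $u$. For each $b\ne a$, node $u$ makes one of its pools \emph{responsible} for the colors of $B_{ab}$. If $b$ is rare at $u$, it chooses a pool that has no edge to class $b$. This ensures the following.
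\begin{equation}\label{eq:pool}
\text{If the pool of $u$ responsible for $B_{ab}$ has an edge to class $b$, then $b$ is not rare at $u$.}
\end{equation}

An edge may lie in a pool at each of its ends. To resolve this, each pool forms $\lfloor\Delta/(16p)\rfloor$ disjoint sets of $2p$ edges. Consider the assignment instance whose demands are these sets and whose slots are the edges of $G$, with each set adjacent to its members. An edge lies in at most two sets, so all loads are at most $1/p$. We solve this instance, and each pool \emph{owns} the edges matched to its sets. Thus each pool owns $\lfloor\Delta/(16p)\rfloor$ edges, and no edge has two owners. We direct each owned edge away from its owner.

\paragraph{Part III, Tentative Colors} Initially, all colors for which a pool is responsible are \emph{unserved} at that pool. We run one \emph{stage} for each power of two $\ell$ with $s/16<\ell\le ks$, in decreasing order. A stage has $2Q^2$ \emph{iterations}, so the total number of iterations is $R=O(\log k)=O(\log p)$. In stage $\ell$, let
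\[
g=\frac{\ell}{Q^2},\qquad y=\left\lfloor\frac{\Delta}{p^2g}\right\rfloor,\qquad z=\left\lceil\frac{\Delta}{p^4g}\right\rceil.
\]
Since $s\ge p\ge16Q^2$, the number $g$ is a positive integer. Since $g\le ks\le\Delta/p^8$, rounding changes $y$ and $z$ by at most a factor of two. Also, $g>s/(16Q^2)\ge\Delta/(32Q^2p^{17})$. Hence
\begin{equation}\label{eq:yz}
z/y\le4/p^2\qquad\text{and}\qquad y\le p^{16}.
\end{equation}
In an iteration, a pool is \emph{active} if it has at least $\ell$ unserved colors. The iteration has four steps.

\begin{enumerate}[(1)]
\item Each active pool selects $\ell$ of its unserved colors, and $y$ disjoint groups of $g$ owned edges that it has not selected before. These edges get the $\ell$ colors as their list. There are enough edges, as $R\Delta/p^2\le\lfloor\Delta/(16p)\rfloor$.

\item For each class $a$, each node $w$ divides the edges selected in this iteration that enter $w$ from class $a$ into at most $z$ groups of size at most $g$. This is possible because such edges exist only if $a$ is rare at $w$.

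\item Each selected edge now joins a group at its tail to a group at its head. The groups thus form a bipartite graph of maximum degree at most $g$, with lists of size $Q^2g$. We color its edges by Lemma~\ref{lem:bipartite}. The resulting colors are the \emph{tentative colors} of these edges.

\item If at least $y/(2Q^2)$ of the edges that a pool selected in this iteration have tentative color $c$, then $c$ becomes \emph{served} at that pool, and these edges are its \emph{candidates}.
\end{enumerate}

\paragraph{Part IV, Final Colors} Form an assignment instance with a demand $(u,c)$ for each color $c$ served at a pool of $u$. For each of its candidates $u\to w$, this demand is adjacent to the slot $(w,c)$. Since $G$ is simple, the degree of a demand is its number of candidates. We solve this instance. If $(u,c)$ is matched to $(w,c)$, we call $u\to w$ a \emph{$c$-arc}. Finally, a $c$-arc $u\to w$ receives color $c$, unless some $c$-arc enters $u$. All other edges stay uncolored.

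\subsection{Analysis and Wrap-up}\label{sec:analysis}

We show that few colors stay unserved, that the instance of Part~IV has small loads, and that each served color ends up at the node that wants it.

\begin{lemma}\label{lem:served}
After Part~III, every pool has fewer than $s/8$ unserved colors.
\end{lemma}

\begin{proof}
We claim that each pool has fewer than $2\ell$ unserved colors before stage $\ell$, and fewer than $\ell$ after it. For the first stage, the first statement holds because $2\ell>ks$.

Consider an active pool in an iteration of stage $\ell$. It selects $yg$ edges. The colors that do not become served account for at most $\ell\cdot y/(2Q^2)=yg/2$ of them. Each color appears at most once per group, hence at most $y$ times. So at least $g/2$ colors become served. A pool that is active in all $2Q^2$ iterations therefore serves at least $\ell$ colors. A pool that is inactive at some point already has fewer than $\ell$ unserved colors. This proves the claim by induction. The last stage has $\ell\le s/8$.
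\end{proof}

\begin{lemma}\label{lem:load}
The instance of Part~IV has loads at most $1/p$ and degrees at most $p^{16}$.
\end{lemma}

\begin{proof}
Consider a slot $(w,c)$ with $c\in B_{ab}$, and one iteration. An edge entering $w$ with tentative color $c$ comes from class $a$ or $b$. There are at most $2z$ groups at $w$ for these two classes, and each has at most one such edge. If the edge becomes a candidate, its demand has degree at least $y/(2Q^2)$. By \eqref{eq:yz}, the iteration adds at most
\[
2z\cdot\frac{2Q^2}{y}\le\frac{16Q^2}{p^2}
\]
to the load. Over all iterations, the load is at most $16Q^2R/p^2\le1/p$.

A demand has degree at most $y\le p^{16}$. It therefore adds at least $p^{-16}$ to the load of each of its slots, so slots have degree at most $p^{15}$.
\end{proof}

\begin{lemma}\label{lem:proper}
Part~IV produces a proper partial edge-coloring. If $c$ is served at a pool of $w$, then $c\in U(w)$.
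\end{lemma}

\begin{proof}
An edge has at most one owner and one tentative color, so it receives at most one color. Fix a color $c$. At most one $c$-arc leaves a node, and at most one enters it. If both exist, the leaving arc is not colored. Hence the coloring is proper.

Now let $c$ be served at a pool of $w$, so that a $c$-arc leaves $w$. If no $c$-arc enters $w$, then the leaving arc is colored and we are done. Otherwise, let $u\to w$ be the entering $c$-arc. We show that this arc is colored.

Let $a$ and $b$ be the classes of $u$ and $w$. They differ, because the edge is good for $u$. Both nodes want $c$, so $c\in B_{ab}$. The arc lies in the pool of $u$ responsible for $B_{ab}$. By \eqref{eq:pool}, class $b$ is not rare at $u$. Suppose that there is a $c$-arc $x\to u$. Node $x$ wants $c$ and is not in the class of $u$, so it is in class $b$. Since that arc is good for $x$, class $b$ is rare at $u$, a contradiction. Thus no $c$-arc enters $u$, and $u\to w$ receives color $c$.
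\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slack}]
By Lemmas~\ref{lem:served} and~\ref{lem:proper}, a full node misses fewer than $s/4$ of the colors that it wants. Any two full nodes want a common block: $B_{ab}$ if their classes are $a\ne b$, and any block involving $a$ if both are in class $a$. So they share at least $s/2$ colors.

Part~I takes $O(\log^*n)$ rounds, and Part~III takes $O(\log p\cdot\log^*n)$ rounds. Parts~II and~IV each solve one assignment instance with at most $n\Delta$ demands, loads at most $1/p$, and degrees at most $p^{16}$. Adjacent demands and slots are held by equal or adjacent nodes of $G$, so the instances can be simulated with constant overhead. Each takes $O(\log_pn)$ rounds by Lemma~\ref{lem:hall}, or $O(1+\log_p\log n)$ rounds with high probability by Lemma~\ref{lem:hallrand}.
\end{proof}

\section{Edge-Coloring}

We now combine the two components.

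\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $\eps_0=\lceil p_0\rceil^{-18}$ and $p=\lfloor\eps^{-1/18}\rfloor$. Then $p\ge p_0$, $p^{18}\le1/\eps\le\Delta$, and $\log p=\Theta(\log(1/\eps))$. Apply Lemma~\ref{lem:slack}, and let $\sigma=\lfloor s/4\rfloor$. Note that $\sigma\ge\Delta/p^{18}\ge\eps\Delta$. Every edge $\{u,v\}$ now satisfies
\begin{equation}\label{eq:saving}
\deg(u)+\deg(v)-|U(u)\cap U(v)|\le2\Delta-2\sigma.
\end{equation}
If both ends are full, this follows from Lemma~\ref{lem:slack}. Otherwise, the left side is less than $3\Delta/2$.

Let the \emph{main palette} consist of the first $P=2\Delta-1-2\sigma$ colors. It contains all colors used so far. An uncolored edge $e=\{u,v\}$ has a list $L_e$ of $P-|U(u)\cup U(v)|$ available colors in the main palette. The number of uncolored edges adjacent to it is $d_e=\deg(u)+\deg(v)-2-|U(u)|-|U(v)|$. By \eqref{eq:saving},
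\[
|L_e|-d_e=P+2-\bigl(\deg(u)+\deg(v)-|U(u)\cap U(v)|\bigr)\ge1.
\]
So the uncolored edges form a greedy instance on the main palette.

Apply Lemma~\ref{lem:halving} until the maximum uncolored degree is at most $\sigma/C$, where $C$ is the constant of Lemma~\ref{lem:linear}. This takes $O(\log(C\Delta/\sigma))=O(\log p)$ applications. Then color all remaining edges by Lemma~\ref{lem:linear}, using at most $\sigma$ new colors. The total number of colors is at most
\[
P+\sigma=2\Delta-1-\sigma\le(2-\eps)\Delta-1.
\]
These steps are deterministic and take $O(\log p\cdot\log^*n)$ rounds. Adding the time of Lemma~\ref{lem:slack} gives both stated bounds.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rand}]
Let $\Lambda=\log n$ in the deterministic case, and $\Lambda=\log\log n$ in the randomized case. Set $j=\sqrt{\Lambda/\log^*n}$. We may assume that $n$ is large enough that $2^{-j}\le\eps_0$.

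If $\Delta\ge2^j$, apply Theorem~\ref{thm:tradeoff} with $\eps=2^{-j}$. This takes $O(\Lambda/j+j\log^*n)=O(\sqrt{\Lambda\log^*n})$ rounds. If $\Delta<2^j$, give every edge the list $\{1,\dots,2\Delta-1\}$. This is a greedy instance, and $\lceil j\rceil$ applications of Lemma~\ref{lem:halving} color all of it, in $O(j\log^*n)=O(\sqrt{\Lambda\log^*n})$ rounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fewer}]
Let $j=\sqrt{\log n/\log^*n}$, and apply Theorem~\ref{thm:tradeoff} with $\eps=\max\{1/\Delta,2^{-j}\}$. Since $\eps\Delta\ge1$, at most $2\Delta-2$ colors are used.
\end{proof}

\section{Open Problems}

\paragraph{The Exact Complexity} We do not prove a lower bound, and the gap between $\Omega(\log^*n)$ and Theorem~\ref{thm:main} remains. Our algorithm is slowest from about $\Delta=2^{\sqrt{\log n}}$ on, where it spends its time on degree halving. A lower bound of $\Omega(\min\{\log\Delta,\log_\Delta n\})$ would show that Theorem~\ref{thm:main} is optimal up to a factor of $\sqrt{\log^*n}$. Does such a bound hold, or can several halvings be carried out at once?

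\paragraph{Lists and Hypergraphs} The algorithm of \cite{FGK17} also handles arbitrary lists and hypergraphs of bounded rank. For lists of size $d_e+1$, repeating Lemma~\ref{lem:halving} gives $O(\log\Delta\cdot\log^*n)$ rounds, but our slack generation needs a common palette. In hypergraphs, a demand would need several slots at once, which Lemma~\ref{lem:hall} does not provide. Do these problems have sublogarithmic algorithms?

\paragraph{Small Messages} Lemma~\ref{lem:hall} collects entire neighborhoods, and we place no limit on local computation. Can sublogarithmic time be achieved with messages of $O(\log n)$ bits?

\appendix

\section{Proof of the Sampling Lemma of Section~\ref{sec:halving}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Given offsets, a set $F\subseteq I$, and shifts $b=(b_e)_{e\in F}$, let $n_c$ be the number of pairs $(e,i)$ with $e\in F$ and $S_e(a_{e,i}+b_e)=c$. Define the \emph{excess}
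\[
X(F,b)=\sum_c\max\{0,n_c-h\}.
\]

\paragraph{Small Excess Suffices} We claim that it is enough to find offsets with
\begin{equation}\label{eq:excess}
X(F,b)\le\delta m|F|\qquad\text{for all $F$ and $b$.}
\end{equation}
Fix shifts for all of $I$, and form a flow network. The source has an arc of capacity $(1-\delta)m$ to each $e\in I$. Each $e$ has one unit arc for each of its $m$ entries, leading to the color of that entry. Each color has an arc of capacity $h$ to the sink. A cut whose source side meets $I$ in $F$ has capacity at least
\[
(1-\delta)m|I\setminus F|+\sum_c\min\{h,n_c\}=(1-\delta)m|I\setminus F|+m|F|-X(F,b).
\]
By \eqref{eq:excess}, this is at least $(1-\delta)m|I|$. So there is an integral flow that saturates all source arcs. We keep the entries that it uses, which proves the claim.

Call two elements of $I$ \emph{adjacent} if their sequences share a color. Each element is adjacent to at most $K\cdot\lambda K\le K^2$ others. The excess is additive over the connected components of $F$, so we need \eqref{eq:excess} only for nonempty connected sets $F$.

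\paragraph{One Set} Choose all offsets independently and uniformly from $\Z_K$, and fix $F$ and $b$. Each $n_c$ is a sum of independent indicators. Its mean $\mu_c$ is at most $\lambda m$, its variance is at most $\mu_c$, and $\sum_c\mu_c=m|F|$.

In case (a), we use $\max\{0,x-t\}\le x^2/(4t)$ with $x=n_c-\mu_c$ and $t=h-\mu_c\ge1/(2\delta)$. In case (b), we use $\max\{0,n_c-1\}\le n_c(n_c-1)/2$, whose expectation is at most $\mu_c^2/2$. In both cases,
\[
\E\max\{0,n_c-h\}\le\delta\mu_c/2,\qquad\text{and so}\qquad\E X(F,b)\le\delta m|F|/2.
\]
The excess depends on $m|F|$ offsets, and changing one of them changes it by at most $1$. McDiarmid's inequality gives
\[
\Pr\bigl[X(F,b)>\delta m|F|\bigr]\le\exp(-\delta^2m|F|/2)\le K^{-10|F|}.
\]
Let $A_F$ be the event that \eqref{eq:excess} fails for $F$ and some $b$. There are $K^{|F|}$ choices of $b$, so $\Pr[A_F]\le K^{-9|F|}$.

\paragraph{All Sets} We apply the general Lov\'asz Local Lemma to the events $A_F$, for nonempty connected $F$, with weights $x_F=K^{-7|F|}$. The event $A_F$ is mutually independent of all $A_{F'}$ with $F'\cap F=\emptyset$. In a graph of maximum degree at most $K^2$, a given element lies in at most $(4K^2)^f\le K^{4f}$ connected sets of size $f$. Hence, for each $e\in I$,
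\[
\sum_{F'\ni e}x_{F'}\le\sum_{f\ge1}K^{-3f}\le\frac17.
\]
It follows that
\[
x_F\prod_{F'\colon F'\cap F\ne\emptyset}(1-x_{F'})\ \ge\ K^{-7|F|}\left(\frac67\right)^{|F|}\ \ge\ K^{-9|F|}\ \ge\ \Pr[A_F].
\]
So there are offsets for which no $A_F$ occurs. A node can find them by exhaustive search.
\end{proof}

\end{document}
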